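\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hi}{\operatorname{Hi}}
\newcommand{\Lo}{\operatorname{Lo}}

\begin{document}

\title[Inequalities along the Cubes]{Improving, Fractional and Maximal Inequalities along the Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a cubic polynomial with integer coefficients. For $N\in\mathbb N$ and $0<\lambda<1$, put
\[
A_Nf(x)=\frac1N\sum_{n=1}^N f(x-P(n)),\qquad
I_\lambda f(x)=\sum_{n=1}^\infty \frac{f(x-P(n))}{n^\lambda}.
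\]
We prove the endpoint improving inequality
\[
\|A_Nf\|_{5/2}\ll N^{-3/5}\|f\|_{5/3}.
\]
It determines the order of every $\ell^p\to\ell^q$ norm of $A_N$, and it settles the conjecture of Stein and Wainger on $I_\lambda$ in degree three. We also find the range of sparse bounds for the maximal function, up to its boundary, and the exact improving range when $n$ runs over the primes. In higher degrees, the conjecture is proved for part of the range of $\lambda$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine the $\ell^p\to\ell^q$ behavior of averages and fractional integrals along a cubic polynomial. For $P\in\Z[n]$ of degree $k$, $0<\lambda<1$, and $f:\Z\to\mathbb R$, define
\[
A_Nf(x):=\frac1N\sum_{n=1}^N f(x-P(n)),\qquad
I_\lambda f(x):=\sum_{n=1}^\infty \frac{f(x-P(n))}{n^\lambda}.
\]
The scale free improving inequality for the averages is
\begin{equation}\label{e:scalefree}
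\|A_Nf\|_q\ll N^{-k(\frac1p-\frac1q)}\|f\|_p .
\end{equation}
Simple examples confine $(1/p,1/q)$ to the closed triangle
\[
\mathbf T_k=\bigl\{(\tfrac1p,\tfrac1q)\;:\; 0\le k(\tfrac1p-\tfrac1q)\le \min(\tfrac1p,\tfrac1{q'})\bigr\}.
\]
That this triangle is the correct range was conjectured by Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY}; see also \cite{DHV}. The vertices of $\mathbf T_3$ are $(0,0)$, $(1,1)$ and $(3/5,2/5)$. Our first theorem covers this triangle, with its boundary.

\begin{thm}\label{t:improve}
Let $k=3$. For all $1\le p\le q\le\infty$ and $N\ge1$,
\[
\|A_N\|_{\ell^p\to\ell^q}\simeq N^{-3(\frac1p-\frac1q)}+N^{-\frac1p}+N^{-\frac1{q'}} .
\]
In particular, \eqref{e:scalefree} holds if and only if $(1/p,1/q)\in\mathbf T_3$.
\end{thm}

The problem for $I_\lambda$ is older. The conjecture, which comes from the work of Stein and Wainger \cite{SW1} on $P(n)=n^k$ and is stated in \cite{Pierce}, is that $I_\lambda$ maps $\ell^p$ to $\ell^q$ if and only if
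\begin{equation}\label{e:SW}
\frac1q\le\frac1p-\frac{1-\lambda}{k},\qquad \frac1q<\lambda,\qquad \frac1p>1-\lambda .
\end{equation}
As far as we know, it had been established only for $k\le2$.

\begin{thm}\label{t:frac}
Let $k=3$, $0<\lambda<1$ and $1\le p,q\le\infty$. Then $I_\lambda$ is bounded from $\ell^p$ to $\ell^q$ if and only if \eqref{e:SW} holds.

The same equivalence holds for every $k\ge4$ when $0<\lambda\le 5/12$, and for $k=4$ when $1/2<\lambda<1$.
\end{thm}

We do not settle the remaining cases in degree four and higher.

There are two companion results. Write $\langle f\rangle_{I,p}^p=|I|^{-1}\sum_{x\in I}|f(x)|^p$. A collection $\mathcal S$ of intervals is \emph{sparse} if there are disjoint sets $E_I\subset I$, for $I\in\mathcal S$, with $|E_I|\ge|I|/2$.

\begin{thm}\label{t:sparse}
Let $k=3$ and let $(1/p,1/q)$ be in the interior of $\mathbf T_3$. For finitely supported $f,g\ge0$ there is a sparse collection $\mathcal S$ with
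\[
\bigl\langle \sup_N A_Nf,g\bigr\rangle\ll\sum_{I\in\mathcal S}|I|\,\langle f\rangle_{3I,p}\langle g\rangle_{I,q'} .
\]
This fails if $p<q$ and $(1/p,1/q)\notin\mathbf T_3$.
\end{thm}

\begin{thm}\label{t:primes}
Let $k=3$ and $1\le p\le q\le\infty$, and let $\Lambda$ be the von Mangoldt function. The averages
\[
A_N^\Lambda f(x):=\frac1N\sum_{n=1}^N\Lambda(n)f(x-P(n))
\]
satisfy \eqref{e:scalefree} if and only if $p=q$ or $(1/p,1/q)$ is in the interior of $\mathbf T_3$.
\end{thm}

The usual approach to these questions is through moments of the Weyl sum $\widehat A_N$. For the cubes, the conjectured bound for the sixth moment, Hypothesis $K^*$, combines with the Hausdorff--Young inequality to give the pairs $(p,p')$ with $p>12/7$. That is short of $5/3$. We use instead two ideas that have counterparts in the work of Giannitsi, Lacey, Mousavi and Rahimi \cite{GLMR} on primes in progressions.

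The first is to prove improving inequalities that are \emph{uniform over progressions}. The operator $A_N^*A_N$ is controlled by an average, over $y\le N$, of quadratic averages whose kernels live on $y\Z$. Each of these satisfies an inequality with constant independent of $y$, and the bound is large only for sets that cluster in progressions of spacing $y$. No set can cluster in this way for many $y$ at once. This is Lemma~\ref{l:progression}. The differencing in its proof is Davenport's \cite{Dav}, from Waring's problem. For $P(n)=n^k$, the resulting mean value estimate for an arbitrary set is in essence that of Kawada and Wooley \cite{KW}, and we claim no novelty for it. Our point is that it reaches the vertex of $\mathbf T_3$.

This step loses a factor $N^\epsilon$ on dense sets. No such loss is allowed in Theorem~\ref{t:improve}, or in the case of equality in \eqref{e:SW}. The second idea removes it. As in \cite{GLMR}, we form a High/Low decomposition in which the \emph{height} of a rational is read from its Gauss sum, and not from its denominator $m$. For the cubes, the Gauss sum is $O(m^{-1/2})$ for prime $m$, but equals $m^{-1/3}$ when $m$ is the cube of a large prime. Such denominators are rare, and ordering by height takes advantage of this. See Lemma~\ref{l:height}. The two ideas combine in Proposition~\ref{p:main}, which is strong enough to give the strong type inequality at the vertex.

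\smallskip
Bourgain \cite{B89} proved the $\ell^p$ maximal inequality for polynomial averages. The case $k=2$ of the conjecture on $I_\lambda$ is due to Stein and Wainger \cite{SW1,SW2}, Oberlin \cite{Ob}, and Ionescu and Wainger \cite{IW}. For $k\ge3$, Pierce \cite{Pierce} obtained results for $\lambda$ close to one, and the counting arguments of \cite{Ob,DHV} apply to $\lambda\le1/3$. Improving and sparse bounds for the squares were proved by Han, Lacey and Yang \cite{HLY}, and squares of primes are treated by Mousavi \cite{Mou}. For cubics and $q=p'$, the range in \cite{HKLMY} is $p>24/13$; Hua's eighth moment estimate corresponds to $p=16/9$. Sharp improving ranges are also known for the paraboloid \cite{DDL} and the sphere \cite{HY}. The latter paper, like this one, uses the circle method for dense sets and a counting argument for thin sets.

\smallskip
In \S\ref{s:prelim} we count rationals by height and prove the inequality on progressions. The multipliers are approximated in \S\ref{s:approx}, and the High and Low parts are estimated in \S\ref{s:hilo}. The four theorems are proved in \S\ref{s:proofs}.

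\section{Preliminaries}\label{s:prelim}

The polynomial $P$ is fixed, with degree $k\ge3$ and leading coefficient $c_k$. Implied constants may depend on $P$, on the exponents, and on fixed parameters such as $\epsilon$, $s$ and $J$. We set $e(t)=e^{2\pi it}$ and $\widehat f(\theta)=\sum_x f(x)e(-x\theta)$, and identify convolution operators with their kernels. The distance from $\theta$ to $\Z$ is $\|\theta\|$, the set of units modulo $m$ is $\A_m$, and $\varpi$ is always a prime.

Fix a smooth $w\ge\one_{[1,2]}$ with compact support in $(1/2,4)$. For $N=1,2,4,\dots$ put
\[
B_Nf(x)=\frac1N\sum_n w(n/N)f(x-P(n)),
\]
and define $B_N^\Lambda$ by inserting the weight $\Lambda(n)$. In these operators $N$ is always a power of two. Their kernels are supported in $[-\ell_N,\ell_N]$, where $\ell_N=C_PN^k$, and $C_P$ is a power of two so large that $|P(t)|\le\ell_N$ on $[0,4N]$. For $f\ge0$,
\begin{equation}\label{e:compare}
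A_Mf\le\sum_{N\le M}\frac NM B_Nf,\qquad B_Nf\ll A_{4N}f,\qquad I_\lambda f\le\sum_N N^{1-\lambda}B_Nf .
\end{equation}
The first inequality also holds with the weight $\Lambda$.

The following notation is used throughout. For nonempty finite $F,G\subset\Z$,
\[
X=(|F||G|)^{1/2},\qquad \delta=X^{-1}\langle B_N\one_F,\one_G\rangle,\qquad
\delta^\Lambda=X^{-1}\langle B^\Lambda_N\one_F,\one_G\rangle .
\]
These are unchanged if $(F,G)$ is replaced by $(-G,-F)$, so the roles of $|F|$ and $|G|$ can always be exchanged. The kernel of $B_N$ has bounded mass and is $O(1/N)$. Hence
\begin{equation}\label{e:trivial}
\delta X\ll\min(|F|,|G|),\qquad \delta\ll\min(1,X/N).
\end{equation}
By Chebyshev's estimate, the first of these also holds for $\delta^\Lambda$.

A positive operator $T$ has \emph{restricted weak type} at $(1/p,1/q)$, with constant $C$, if $\langle T\one_F,\one_G\rangle\le C|F|^{1/p}|G|^{1/q'}$ for all $F,G$. Such bounds extend to convex hulls by taking geometric means. We use the Marcinkiewicz theorem in this form. Take a segment parallel to the diagonal, in the region $1<p<q<\infty$. If $T$ has restricted weak type at both ends with constant $C$, then $\|T\|_{\ell^p\to\ell^q}\ll C$ at each interior point.

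We also need Bourgain's multifrequency inequality \cite[\S4]{B89}, in its form for the integers.

\begin{lemma}\label{l:multi}
Let $\Xi\subset\T$ be finite and nonempty, and let $\Pi_j$ be the Fourier projection onto the $2^{-j}$ neighborhood of $\Xi$. Then
\[
\bigl\|\sup_j|\Pi_jf|\bigr\|_2\ll\log^2(2|\Xi|)\,\|f\|_2 .
\]
\end{lemma}

\subsection{Gauss Sums and Height}

For $a\in\A_m$, the Gauss sums for the integers and for the primes are
\[
\Upsilon(a/m)=\frac1m\sum_{r\bmod m}e(-aP(r)/m),\qquad
\Upsilon^\Lambda(a/m)=\frac1{|\A_m|}\sum_{r\in\A_m}e(-aP(r)/m).
\]

\begin{definition}\label{d:height}
Let $\rho$ be the multiplicative function such that $\rho(\varpi^l)$ is the largest of the numbers $|\Upsilon(a/\varpi^l)|$ and $|\Upsilon^\Lambda(a/\varpi^l)|$, for $a\in\A_{\varpi^l}$. The \emph{height} of $m$ is $h(m)=1/\rho(m)\in[1,\infty]$.
\end{definition}

By the Chinese Remainder Theorem, both Gauss sums at $a/m$ are at most $1/h(m)$ in modulus.

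\begin{lemma}\label{l:height}
For $s>k+1$ we have $\sum_{m\ge1} m\,h(m)^{-s}<\infty$.
\end{lemma}

\begin{proof}
This is a classical singular series computation. Let $S\in\Z[n]$ have degree $k$, and let $D$ be the greatest common divisor of $m$ and the nonconstant coefficients of $S$. Hua's estimate \cite[Theorem 7.1]{V} is
\[
\frac1m\sum_{r\bmod m}e(S(r)/m)\ll_{k,\epsilon}(m/D)^{-1/k+\epsilon}.
\]
Take $m=\varpi^l$. For $S=-aP$ we have $D\le|c_k|$. The terms with $\varpi\mid r$ contribute $\varpi^{-1}$ times the normalized sum for $S(u)=-aP(\varpi u)$, and there $D\le|c_k|\varpi^k$. It follows that
\begin{equation}\label{e:hua}
\rho(\varpi^l)\ll\varpi^{l(-1/k+\epsilon)} .
\end{equation}
So each Euler factor of our series is finite.

Now let $\varpi\nmid k!\,c_k$. Weil's bound $|\Upsilon(a/\varpi)|\le(k-1)\varpi^{-1/2}$ gives $\rho(\varpi)\ll\varpi^{-1/2}$. For $l\ge2$, replace $r$ by $r+\varpi^{l-1}v$ in either Gauss sum, and average over $v$ modulo $\varpi$. Only the $r$ with $\varpi\mid P'(r)$ survive, and they lie in at most $k-1$ classes modulo $\varpi$. Thus $\rho(\varpi^l)\ll\varpi^{-1}$. Use this for $2\le l\le k$, and \eqref{e:hua} for $l>k$, to get
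\[
\sum_{l\ge1}\varpi^l\rho(\varpi^l)^s\ll\varpi^{1-s/2}+\varpi^{k-s}+\varpi^{(k+1)(1-s/k+s\epsilon)} .
\]
As $s>k+1\ge4$, all three exponents are less than $-1$ when $\epsilon$ is small. The Euler product converges.
\end{proof}

\subsection{Improving Inequalities on Progressions}

Fix an integer $M\ge2$. For $S\in\Z[n]$, finite $F\subset\Z$ and $y\in\mathbb N$, set
\begin{gather*}
r_S(x)=\#\{1\le n\le M: x-S(n)\in F\},\\
\mathcal I_S=\sum_{x\in F}r_S(x),\qquad \mathcal E_S=\sum_{x\in\Z}r_S(x)^2,\\
D_y=\#\{(u,v)\in F^2: u\ne v,\ u\equiv v\bmod y\}.
\end{gather*}
The quantity $D_y$ measures the clustering of $F$ in progressions of spacing $y$. It is important that the pairs $u=v$ are omitted, since this keeps $M^\epsilon$ out of the first term in the bounds below.

\begin{lemma}\label{l:progression}
Let $F$ have diameter at most $M^k$. Suppose $2\le j\le\deg S\le k$, and put $\tau=2^{1-j}$. For all $y\in\mathbb N$,
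\begin{equation}\label{e:I}
\mathcal I_{yS}\ll M^{1-2\tau}|F|+M^{1-j\tau+\epsilon}|F|^{1-\tau}D_y^{\tau}.
\end{equation}
If in addition $\deg S\ge j+1$, then
\begin{equation}\label{e:E}
\mathcal E_{yS}\ll M^{2-2\tau}|F|+M^{2-(j+1)\tau+\epsilon}|F|^{1-\tau}D_y^{\tau}.
\end{equation}
The implied constants depend only on $k$ and $\epsilon$, and not on $y$ or $S$.
\end{lemma}

\begin{proof}
We begin with \eqref{e:I} for $j=2$. By Cauchy--Schwarz, $\mathcal I_{yS}^2$ is at most $|F|$ times the number of triples $(x,n,n')$ for which
\[
x,\qquad u=x-yS(n),\qquad v=x-yS(n')
\]
all lie in $F$. At most $k\mathcal I_{yS}$ of these have $u=v$. For the others, $(u,v)$ is one of the pairs counted by $D_y$, and
\[
S(n)-S(n')=(v-u)/y\ne0 .
\]
Fix $(u,v)$. The difference $z=n-n'$ divides $v-u$, so it has $O(M^\epsilon)$ possible values. For each of them, $S(n'+z)-S(n')$ is a nonconstant polynomial in $n'$, which leaves at most $k$ choices of $n'$. Then $n$ and $x$ are determined. We have shown that
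\[
\mathcal I_{yS}^2\ll|F|\,(\mathcal I_{yS}+M^\epsilon D_y),
\]
and so $\mathcal I_{yS}\ll|F|+M^\epsilon(|F|D_y)^{1/2}$, as required.

Next, assume \eqref{e:I} for some $j$, and let $\deg S\ge j+1$. Write
\[
S(n+z)-S(n)=zS_z(n),\qquad 1\le z\le M .
\]
Then $S_z\in\Z[n]$ has degree at least $j$. Expand the square in $\mathcal E_{yS}$ and sort the terms by $z=|n-n'|$. This gives
\[
\mathcal E_{yS}\le M|F|+2\sum_{z=1}^M\mathcal I_{yzS_z}.
\]
Apply \eqref{e:I} to each term, with spacing $yz$. A pair counted by $D_{yz}$ is counted by $D_y$, and $z$ divides its difference. Hence $\sum_zD_{yz}\ll M^\epsilon D_y$, and by H\"older's inequality
\[
\sum_{z=1}^MD_{yz}^\tau\ll M^{1-\tau+\epsilon}D_y^\tau .
\]
Since $2\tau\le1$ and $\epsilon$ is arbitrary, \eqref{e:E} follows. Finally, $\mathcal I_{yS}^2\le|F|\,\mathcal E_{yS}$, so \eqref{e:E} implies \eqref{e:I} for $j+1$. This completes the induction.
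\end{proof}

This gives the estimate that we use for thin sets.

\begin{lemma}\label{l:thin}
For $3\le j\le k$ and all $F,G$,
\begin{equation}\label{e:thin}
\delta\ll N^{-2^{2-j}}+N^\epsilon\bigl(|F|/N^j\bigr)^{2^{1-j}} .
\end{equation}
The same holds with $|G|$ or $X$ in place of $|F|$.
\end{lemma}

\begin{proof}
Suppose first that $F$ lies in an interval of length $N^k$. Use \eqref{e:E} with $M=4N$, $y=1$, $S=P$, and $j-1$ in place of $j$. As $D_1\le|F|^2$,
\[
\|B_N\one_F\|_2^2\ll N^{-2\tau}|F|+N^{-j\tau+\epsilon}|F|^{1+\tau},\qquad\tau=2^{2-j}.
\]
A general $F$ is cut into pieces by consecutive intervals of length $N^k$. The images of the pieces under $B_N$ have boundedly overlapping supports, and the right side is superadditive in $|F|$. So the bound holds for all $F$, and Cauchy--Schwarz gives \eqref{e:thin}. The last assertion follows from symmetry and $\min(|F|,|G|)\le X$.
\end{proof}

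\section{Approximation}\label{s:approx}

In this section and the next, $N\ge N_0$ for a large constant $N_0$. Let $\Phi_N(x)\,dx$ be the image under $P$ of the measure $N^{-1}w(t/N)\,dt$. The polynomials $N^{-k}P(Nt)$ converge to $c_kt^k$, whose derivative does not vanish on $[1/2,4]$. So $\Phi_N$ is smooth, is supported in $[-\ell_N,\ell_N]$, and its $i$th derivative is $O_i(N^{-k(i+1)})$. We restrict $\Phi_N$ to $\Z$. By Poisson summation, for $|\beta|\le1/2$,
\begin{align}
\widehat\Phi_N(\beta)&\ll(1+N^k|\beta|)^{-3},\label{e:decay}\\
\widehat\Phi_N(\beta)&=\frac1N\int w(t/N)e(-\beta P(t))\,dt+O(N^{-1}).\label{e:poisson}
\end{align}
The contribution of the denominator $m$ is the kernel
\[
L_{N,m}(x)=\Phi_N(x)\sum_{a\in\A_m}\Upsilon(a/m)e(ax/m),
\]
whose Fourier transform is $\sum_{a}\Upsilon(a/m)\widehat\Phi_N(\theta-a/m)$. Define $L^\Lambda_{N,m}$ in the same way from $\Upsilon^\Lambda$.

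Three classical estimates are needed. Let $S$ be a real polynomial of degree $k$, with leading coefficient $b/r$ in lowest terms. Weyl's inequality \cite[Lemma 2.4]{V} is
\begin{equation}\label{e:weyl}
\sum_{n\le M}e(S(n))\ll M^{1+\epsilon}\bigl(r^{-1}+M^{-1}+rM^{-k}\bigr)^{2^{1-k}} .
\end{equation}
By \cite[Theorem 10]{Hua}, for each $J$ there is a $J_1$ with
\begin{equation}\label{e:huaprimes}
\sum_{\varpi\le M}e(S(\varpi))\ll \frac{M}{(\log M)^{J}}\qquad\text{if }\ (\log M)^{J_1}<r\le \frac{M^k}{(\log M)^{J_1}}.
\end{equation}
The Siegel--Walfisz Theorem states that for any $J$, and $a\in\A_m$ with $m\le(\log M)^J$, the sum of $\Lambda(n)$ over $n\le M$, $n\equiv a\bmod m$, is $M/|\A_m|+O(Me^{-c_J\sqrt{\log M}})$.

\begin{thm}\label{t:approx}
Let $R$ be the largest power of two with $R\le N^{1/10}$. There is a constant $c=c(k)>0$ such that
\[
B_N=\sum_{m\le R}L_{N,m}+E_N,\qquad\|\widehat E_N\|_\infty\ll N^{-c}.
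\]
For every $J$ there is a $J_2$ such that, with $R=(\log N)^{J_2}$,
\[
B^\Lambda_N=\sum_{m\le R}L^\Lambda_{N,m}+E^\Lambda_N,\qquad\|\widehat E^\Lambda_N\|_\infty\ll(\log N)^{-J}.
\]
\end{thm}

\begin{proof}
The major arcs are $\|\theta-a/m\|\le RN^{-k}$, for $m\le R$ and $a\in\A_m$. They are disjoint. By \eqref{e:decay}, the rationals whose arcs do not contain $\theta$ contribute $O(R^2\cdot R^{-3})$ to $\sum_m\widehat L_{N,m}(\theta)$. This is acceptable.

Suppose $\theta=a/m+\beta$ is in a major arc. The function $W(t)=w(t/N)e(-\beta P(t))$ has total variation $O(R)$. So its sum over a class modulo $m$ is $m^{-1}\int W+O(R)$. Summing over the classes and using \eqref{e:poisson},
\[
\widehat B_N(\theta)=\Upsilon(a/m)\widehat\Phi_N(\beta)+O(R^2/N).
\]

Suppose $\theta$ is in no major arc, and let $R'=R/|c_k|$. Dirichlet's theorem gives a reduced fraction $b/r$ with $r\le N^k/R'$ and $|c_k\theta-b/r|\le R'/(rN^k)$. If $r\le R'$, then $\theta$ would be in the arc around $b/(rc_k)$. So $r>R'$, and $|c_k\theta-b/r|\le N^{-k}$. The factor $w(n/N)e(-(c_k\theta-b/r)n^k)$ has bounded variation, and is removed by partial summation. Then \eqref{e:weyl} gives $\widehat B_N(\theta)\ll N^{-c}$.

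For $B_N^\Lambda$, the proper prime powers contribute $O(N^{-1/3})$. On a major arc, the Siegel--Walfisz Theorem and partial summation show that the sum of $\Lambda W$ over a reduced class is $|\A_m|^{-1}\int W+O(RNe^{-c'\sqrt{\log N}})$. This produces the main term $\Upsilon^\Lambda(a/m)\widehat\Phi_N(\beta)$, with an error smaller than any power of $1/\log N$. Off the major arcs, take $J_2$ large and use \eqref{e:huaprimes}, with $J+1$ for $J$, in place of \eqref{e:weyl}.
\end{proof}

\section{Estimates for the High and Low Parts}\label{s:hilo}

For $Q\ge1$, we divide the approximation according to Definition~\ref{d:height}:
\[
\Lo_{N,Q}=\sum_{\substack{m\le R\\ h(m)<Q}}L_{N,m},\qquad
\Hi_{N,Q}=\sum_{\substack{m\le R\\ h(m)\ge Q}}L_{N,m}.
\]
Thus $B_N=\Lo_{N,Q}+\Hi_{N,Q}+E_N$.

\begin{lemma}\label{l:hilo}
For $s>k+1$ and $\epsilon>0$,
\begin{align}
|\Lo_{N,Q}(x)|&\ll Q^{s-1}N^{-k}\one_{|x|\le\ell_N},\label{e:lo}\\
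\|\Hi_{N,Q}*f\|_2&\ll Q^{-1}\|f\|_2,\label{e:hi}\\
\bigl\|\sup_{N\ge N_0}|\Hi_{N,Q}*f|\bigr\|_2&\ll Q^{-1+\epsilon}\|f\|_2.\label{e:himax}
\end{align}
The first two estimates also hold for the corresponding parts of $B_N^\Lambda$.
\end{lemma}

\subsection{A Single Scale}

\begin{proof}[Proof of \eqref{e:lo} and \eqref{e:hi}]
For the Low part,
\[
|\Lo_{N,Q}(x)|\le\Phi_N(x)\sum_{h(m)<Q}\frac m{h(m)}\le Q^{s-1}\Phi_N(x)\sum_m m\,h(m)^{-s},
\]
and Lemma~\ref{l:height} applies. In the High part, each Gauss sum is at most $1/Q$. The rationals are separated by $R^{-2}\ge N^{-k}$, so \eqref{e:decay} shows that the multiplier is $O(1/Q)$. Both arguments apply unchanged to $\Upsilon^\Lambda$.
\end{proof}

We deduce the estimate that we use for dense sets.

\begin{lemma}\label{l:dense}
For $s>k+1$, any $J$, and all $F,G$,
\[
\delta\ll N^{-c}+(X/N^k)^{1/s},\qquad\delta^\Lambda\ll(\log N)^{-J}+(X/N^k)^{1/s}.
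\]
\end{lemma}

\begin{proof}
By \eqref{e:trivial} we can assume $X\le N^k$. Theorem~\ref{t:approx}, \eqref{e:lo} and \eqref{e:hi} give
\[
\delta\ll Q^{s-1}X/N^k+Q^{-1}+N^{-c}.
\]
Take $Q=(N^k/X)^{1/s}$. The proof for $\delta^\Lambda$ is the same.
\end{proof}

\subsection{The Supremum over Scales}

\begin{proof}[Proof of \eqref{e:himax}]
This is Bourgain's argument. For $i\ge0$, let $\Xi_i$ consist of the reduced $a/m\in\T$ with $2^{i-1}<m\le2^i$ and $h(m)\ge Q$. There are at most $4^i$ such points, and they are $4^{-i}$ separated. By Lemma~\ref{l:height}, $h(m)\gg m^{1/(k+2)}$. So on $\Xi_i$,
\[
|\Upsilon|\ll\eta_i:=\min(Q^{-1},2^{-i/(k+2)}).
\]
The High part is the sum, over $i$ with $2^{10i}\le N$, of the kernels $H_{N,i}$ below. With $\kappa=\int w$, we compare them to $H'_{N,i}$:
\[
\widehat H_{N,i}(\theta)=\sum_{\xi\in\Xi_i}\Upsilon(\xi)\widehat\Phi_N(\theta-\xi),\qquad
\widehat H'_{N,i}(\theta)=\kappa\sum_{\xi\in\Xi_i}\Upsilon(\xi)\one_{\|\theta-\xi\|\le N^{-k}} .
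\]
Fix $i$ with $\Xi_i$ nonempty, and let $N$ range over $N\ge\max(N_0,2^{10i})$.

Let $d$ be the distance from $\theta$ to $\Xi_i$. Apply \eqref{e:decay} and \eqref{e:poisson} to a nearest point of $\Xi_i$. The other points are at distance at least $4^{-i}/2$ from $\theta$, and together they contribute $O(\eta_i16^iN^{-k})$. Therefore
\[
|\widehat H_{N,i}(\theta)-\widehat H'_{N,i}(\theta)|\ll\eta_i\bigl(\min(N^kd,(N^kd)^{-1})+N^{-1}\bigr).
\]
The sum of the squares over $N$ is $O(\eta_i^2)$. By Plancherel, the maximal function of the differences has norm $O(\eta_i)$ on $\ell^2$.

Define $u$ by $\widehat u(\theta)=\kappa\widehat f(\theta)\sum_{\xi\in\Xi_i}\Upsilon(\xi)\one_{\|\theta-\xi\|<4^{-i}/2}$. Then $\|u\|_2\ll\eta_i\|f\|_2$, and $H'_{N,i}*f$ is the projection of $u$ onto the $N^{-k}$ neighborhood of $\Xi_i$. By Lemma~\ref{l:multi},
\[
\bigl\|\sup_N|H_{N,i}*f|\bigr\|_2\ll(1+i)^2\eta_i\|f\|_2 .
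\]
It remains to note that $\sum_i(1+i)^2\eta_i\ll Q^{-1+\epsilon}$.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

The fixed scale estimates below are trivial for $N<N_0$, and we do not comment on that case.

\subsection{The Improving Inequality}

For cubics, the estimates for thin and dense sets join with no loss.

\begin{prop}\label{p:main}
Let $k=3$ and $s>4$. For all $F,G$,
\[
\delta\ll N^{-1/2}+(X/N^3)^{1/s}.
\]
\end{prop}

\begin{proof}
Put $v=X/N^3$. We can assume $v\le1$. If $v\ge N^{-c}$, Lemma~\ref{l:dense} gives $\delta\ll v+v^{1/s}\ll v^{1/s}$. If $v<N^{-c}$, Lemma~\ref{l:thin} gives $\delta\ll N^{-1/2}+N^\epsilon v^{1/4}$. With $\epsilon=c(1/4-1/s)$, the last term is at most $v^{1/s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:improve}]
Take $s=9/2$ in Proposition~\ref{p:main}. Together with \eqref{e:trivial}, it gives
\[
\delta\ll\min(X/N,N^{-1/2})+\min\bigl((X/N^3)^{2/9},1\bigr).
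\]
In terms of $u=X/N^{1/2}$ and $v=X/N^3$, this reads
\begin{gather*}
\langle B_N\one_F,\one_G\rangle\ll N^{-3/5}(|F||G|)^{3/5}\,\gamma(X),\\
\gamma(X):=\min(u^{4/5},u^{-1/5})+\min(v^{1/45},v^{-1/5}).
\end{gather*}
The function $\gamma$ decays away from the two sizes $X=N^{1/2}$ and $X=N^3$. In particular $\sum_{l\ge0}\gamma(2^{l/2})\ll1$, uniformly in $N$.

Let $f,g\ge0$ be finitely supported. List the integers as $x_1,x_2,\dots$ so that $f(x_n)$ is nonincreasing, and set
\[
F_i=\{x_n:2^i\le n<2^{i+1}\},\qquad a_i=2^{3i/5}f(x_{2^i}),\qquad i\ge0.
\]
Then $|F_i|=2^i$ and $f\le\sum_i2^{-3i/5}a_i\one_{F_i}$, while $\|a\|_2\le\|a\|_{5/3}\ll\|f\|_{5/3}$. Define $G_j$ and $b_j$ from $g$ in the same way. Applying Cauchy--Schwarz for each value of $i+j$,
\[
\langle B_Nf,g\rangle\ll N^{-3/5}\sum_{i,j\ge0}a_ib_j\gamma(2^{(i+j)/2})\ll N^{-3/5}\|a\|_2\|b\|_2 .
\]
We conclude that
\begin{equation}\label{e:vertex}
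\|B_N\|_{\ell^{5/3}\to\ell^{5/2}}\ll N^{-3/5}.
\end{equation}
By \eqref{e:compare} and a geometric series, the same bound holds for $A_N$, for every integer $N$.

At the points $(0,0)$, $(1,1)$ and $(1,0)$, the norm of $A_N$ is at most $1$, $1$ and $3/N$ respectively. The point $(3/5,2/5)$ divides the region $p\le q$ into three triangles. On them, the Riesz--Thorin theorem gives the bounds $N^{-3(1/p-1/q)}$, $N^{-1/p}$ and $N^{-1/q'}$. This proves the upper bound.

For the lower bound, $\|A_N\one_{\{0\}}\|_q\ge N^{-1/q'}$, and the dual example gives $N^{-1/p}$. If $f$ is the indicator of $[-2\ell_N,2\ell_N]$, then $A_Nf=1$ on $[-\ell_N,\ell_N]$. This gives the remaining term.
\end{proof}

\subsection{The Fractional Integral}

We prove Theorem~\ref{t:frac}. The necessity of \eqref{e:SW} is well known. If $I_\lambda$ is bounded, its kernel lies in $\ell^q\cap\ell^{p'}$, which gives the two strict inequalities. For $f$ the indicator of $[-2\ell_N,2\ell_N]$, we have $I_\lambda f\ge N^{1-\lambda}$ on $[-\ell_N,\ell_N]$, which gives the other one.

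For sufficiency in higher degrees, we need two more fixed scale estimates.

\begin{lemma}\label{l:higher}
If $k\ge4$, then $\delta\ll N^{-7/12+\epsilon}X^{1/6}$. If $k=4$ and $s>8$, then $\delta\ll(|F|/N^4)^{1/s}$.
\end{lemma}

\begin{proof}
Let $Y$ be either $X$ or $|F|$. Lemma~\ref{l:thin}, with $j=3$ and $j=4$, gives
\begin{equation}\label{e:two}
\delta\ll N^{-1/2}+N^\epsilon(Y/N^3)^{1/4},\qquad\delta\ll N^{-1/4}+N^\epsilon(Y/N^4)^{1/8}.
\end{equation}
For the first claim take $Y=X$. Use $\delta\ll X/N$ if $X\le N^{1/2}$, the first bound in \eqref{e:two} if $N^{1/2}<X\le N^2$, and the second if $X>N^2$. In each range, every term is at most $N^{-7/12+\epsilon}X^{1/6}$.

For the second claim take $Y=|F|$, and put $v=|F|/N^4$. We can assume $v\le1$ and $\delta>0$. Using the first bound for $1\le|F|\le N^2$ and the second for $|F|>N^2$, we get $\delta\ll N^\epsilon v^{1/8}$. This suffices when $v<N^{-c}$. When $v\ge N^{-c}$, use Lemma~\ref{l:dense} with exponent $7$, and $X\ll|F|/\delta$ from \eqref{e:trivial}. We obtain $\delta\ll v+(v/\delta)^{1/7}$, and so $\delta\ll v^{1/8}$.
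\end{proof}

Assume now that $(p,q)$ satisfies \eqref{e:SW}.

\smallskip\noindent
\textbf{Case 1: small $\lambda$.}
Let $\lambda\le\lambda_0$, where $\lambda_0=2/5$ for $k=3$ and $\lambda_0=5/12$ for $k\ge4$. We claim that
\[
\langle B_N\one_F,\one_G\rangle\ll N^{\mu-1+\epsilon}(|F||G|)^{1-\mu},\qquad0\le\mu\le\lambda_0 .
\]
For $\mu=0$ this is \eqref{e:trivial}. For $\mu=\lambda_0$ it is \eqref{e:vertex} or Lemma~\ref{l:higher}. Geometric means give the rest.

Choose $\mu$ with $\max(1/q,1/p')<\mu<\lambda$, and $\epsilon<\lambda-\mu$. The last series in \eqref{e:compare} is then dominated by a geometric series. So $I_\lambda$ maps $\ell^{r,1}$ to $\ell^{r',\infty}$, where $1/r'=\mu$. As $p<r$ and $q>r'$, we have $\ell^p\subset\ell^{r,1}$ and $\ell^{r',\infty}\subset\ell^q$. This finishes the case.

\smallskip\noindent
\textbf{Case 2: large $\lambda$.}
Here either $k=3$ and $\lambda>2/5$, or $k=4$ and $\lambda>1/2$. For $k=3$, let $\mathbf U$ be the interior of $\mathbf T_3$. For $k=4$, let $\mathbf U$ be the part of the interior of $\mathbf T_4$ where $1/p-1/q<1/8$. This is the open quadrilateral with vertices $(0,0)$, $(1/2,3/8)$, $(5/8,1/2)$ and $(1,1)$. At every point $(a,b)\in\mathbf U$,
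\begin{equation}\label{e:rwt}
\langle B_N\one_F,\one_G\rangle\ll N^{-k(a-b)}|F|^a|G|^{1-b}.
\end{equation}
For $k=3$ this follows from Theorem~\ref{t:improve}. For $k=4$, Lemma~\ref{l:higher} and symmetry give it at $(\frac12+\frac1s,\frac12)$ and $(\frac12,\frac12-\frac1s)$ for all $s>8$. It holds at $(0,0)$ and $(1,1)$ by \eqref{e:trivial}, and we take convex hulls.

Put $\nu=(1-\lambda)/k$. By the assumption on $\lambda$, the open segment
\[
\sigma=\{(a,a-\nu):1-\lambda<a<\lambda+\nu\}
\]
is nonempty and lies in $\mathbf U$. We sum over scales by Bourgain's interpolation argument \cite{B85}. For $(a,b)\in\sigma$, apply \eqref{e:rwt} at the two points $(a\pm\epsilon,b)\in\mathbf U$. Then
\[
\langle I_\lambda\one_F,\one_G\rangle\ll|F|^a|G|^{1-b}\sum_N\min\Bigl(\frac{|F|}{N^k},\frac{N^k}{|F|}\Bigr)^{\epsilon}\ll|F|^a|G|^{1-b}.
\]
So $I_\lambda$ has restricted weak type at each point of $\sigma$. By the Marcinkiewicz theorem, it has strong type there.

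Finally, by \eqref{e:SW} the interval $[1/q+\nu,1/p]$ is nonempty and meets $(1-\lambda,\lambda+\nu)$. So some $(a,b)\in\sigma$ has $a\le1/p$ and $b\ge1/q$. The inclusions $\ell^p\subset\ell^{1/a}$ and $\ell^{1/b}\subset\ell^q$ complete the proof of Theorem~\ref{t:frac}.

\subsection{The Maximal Function}

We prove Theorem~\ref{t:sparse}, using the stopping time scheme of \cite{KLM,HLY}. By \eqref{e:compare}, it suffices to treat $\sup_NB_Nf$. For a dyadic interval $I$, put
\[
\mathcal M_If=\one_I\sup_{N:\,\ell_N\le|I|}B_Nf .
\]
This depends only on the values of $f$ on $3I$. Since $f$ and $g$ are finitely supported, $g\cdot B_Nf$ vanishes for all large $N$. After a translation, it is therefore enough to bound $\langle\mathcal M_{I_0}f,g\rangle$ for one large dyadic interval $I_0$.

Normalize so that $\langle f\rangle_{3I_0,p}=\langle g\rangle_{I_0,q'}=1$. Let $\mathcal B$ consist of the maximal dyadic $I\subset I_0$ for which $\langle f\rangle_{3I,p}$ or $\langle g\rangle_{I,q'}$ exceeds a constant $C_1$. By the Hardy--Littlewood inequality, $\sum_{I\in\mathcal B}|I|\le|I_0|/2$ when $C_1$ is large. Call a dyadic $I\subset I_0$ \emph{good} if it is contained in no member of $\mathcal B$. Let $\mathcal Mf(x)$ be the supremum of $B_Nf(x)$ over those $N$ for which $x$ is in a good interval of length $\ell_N$. Then
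\[
\mathcal M_{I_0}f\le\mathcal Mf+\sum_{I\in\mathcal B}\mathcal M_If .
\]
The sparse bound follows by recursion on the members of $\mathcal B$, once we show that
\begin{equation}\label{e:recurse}
\langle\mathcal Mf,g\rangle\ll|I_0| .
\end{equation}

Let $F_0=3I_0$ and $G_0=I_0$. For $i,j\ge1$, let $F_i$ be the subset of $3I_0$ where $f>2^i$, and $G_j$ the subset of $I_0$ where $g>2^j$. Then
\begin{equation}\label{e:levels}
\langle\mathcal Mf,g\rangle\ll\sum_{i,j\ge0}2^{i+j}\langle\mathcal M\one_{F_i},\one_{G_j}\rangle .
\end{equation}
Fix $F=F_i$ and $G=G_j$, and put $\alpha=2^{-ip}$ and $\beta=2^{-jq'}$. For every good $I$, including $I_0$,
\[
|F\cap3I|\ll\alpha|I|,\qquad|G\cap I|\ll\beta|I| .
\]
Take $Q=(\alpha\beta)^{-1/9}$ and $N_1=N_0Q^{1/c}$.

There are $O(\log2Q)$ scales $N<N_1$. For each of them, apply \eqref{e:vertex} on the good intervals of length $\ell_N$ and add. Each such scale contributes $O((\alpha\beta)^{3/5}|I_0|)$ to $\langle\mathcal M\one_F,\one_G\rangle$.

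For the scales $N\ge N_1$, use the High/Low decomposition. By \eqref{e:lo} with $s=9/2$, the Low part is pointwise $O(Q^{7/2}\alpha)$ on good intervals of length $\ell_N$. It contributes
\[
\ll Q^{7/2}\alpha\beta|I_0|=(\alpha\beta)^{11/18}|I_0|\le(\alpha\beta)^{3/5}|I_0| .
\]
We have $\sum_{N\ge N_1}N^{-c}\ll Q^{-1}$. By this and \eqref{e:himax}, the High and error parts contribute
\[
\ll Q^{-9/10}(\alpha\beta)^{1/2}|I_0|=(\alpha\beta)^{3/5}|I_0| .
\]
Altogether, $\langle\mathcal M\one_F,\one_G\rangle\ll(\alpha\beta)^{3/5-\epsilon}|I_0|$.

Bourgain's theorem \cite{B89}, that $\sup_N|A_Nf|$ is bounded on $\ell^r$ for all $r>1$, bounds the same quantity by $O(\alpha^t\beta^{1-t}|I_0|)$ for each $0<t<1$. By geometric means,
\[
\langle\mathcal M\one_F,\one_G\rangle\ll\alpha^a\beta^{1-b}|I_0|
\]
for each $(a,b)$ in the interior of $\mathbf T_3$. Choose such a point with $a>1/p$ and $b<1/q$. Then the series \eqref{e:levels} converges, and \eqref{e:recurse} is proved.

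For the last assertion of the theorem, take $f=\one_{\{0\}}$ and let $g$ be the indicator of $\{P(n):N<n\le2N\}$, with $N$ large. The left side is at least $1/2$. An interval contributes to the right side only if $0\in3I$ and $|I|\gg N^3$, and a sparse collection has $O(1)$ such intervals in each dyadic range of lengths. As $p<q$, the right side is $O(N^{1/q'-3(1/p-1/q)})$. This forces $3(1/p-1/q)\le1/q'$. Reflecting the two functions and exchanging them gives $3(1/p-1/q)\le1/p$.

\subsection{The Primes}

We prove Theorem~\ref{t:primes}. The case $p=q$ is Chebyshev's estimate. Put $v=X/N^3$ and fix $s>5$. We claim that $\delta^\Lambda\ll v^{1/s}$, and can assume $v\le1$. Choose $J$ with $J(1/5-1/s)\ge1$. If $v\le(\log N)^{-J}$, then \eqref{e:vertex} gives
\[
\delta^\Lambda\ll\delta\log N\ll v^{1/5}\log N\le v^{1/s}.
\]
Otherwise, Lemma~\ref{l:dense} gives $\delta^\Lambda\ll v+v^{1/s}$. This proves the claim.

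The claim is \eqref{e:rwt} for $B_N^\Lambda$ at the point $(\frac12+\frac1{2s},\frac12-\frac1{2s})$, which tends to $(3/5,2/5)$ as $s\to5$. The same bound holds at $(0,0)$ and $(1,1)$, and hence throughout the interior of $\mathbf T_3$. The power of $N$ is constant on segments parallel to the diagonal. So the Marcinkiewicz theorem gives \eqref{e:scalefree} for $B_N^\Lambda$ in the interior. Since $3(1/p-1/q)<1$, we can sum as in \eqref{e:compare} to pass to $A_N^\Lambda$.

Conversely, testing on $\one_{\{0\}}$, and duality, give
\[
\|A_N^\Lambda\|_{\ell^p\to\ell^q}\gg\Bigl(\frac{\log N}N\Bigr)^{\min(1/p,1/q')}.
\]
For $p<q$, this is incompatible with \eqref{e:scalefree} unless $3(1/p-1/q)<\min(1/p,1/q')$. The proof is complete.

\begin{remark}
The vertex of $\mathbf T_k$ corresponds to the estimate $\delta\ll(X/N^k)^{1/(2k-1)}$. Lemma~\ref{l:dense} gives more than this for $X\ge N^{k-c}$, in every degree $k\ge3$. What remains open concerns thin sets. There Lemma~\ref{l:thin} has the exponent $2^{1-k}$, which exceeds $1/(2k-1)$ for $k=3$ but not for $k\ge4$.
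\end{remark}

\end{document}
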